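\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathbf e}

\begin{document}

\title{Gaps between the denominators of Egyptian fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{R\'esum\'e}\end{center}
{\small Erd\H{o}s a conjectur\'e que, dans toute \'ecriture de $1$ comme somme d'au moins deux fractions unitaires distinctes, deux d\'enominateurs successifs diff\`erent d'au moins $3$. Nous le d\'emontrons \`a un nombre fini d'exceptions pr\`es. Pour cela, nous montrons que, si $\lambda>8/3$ et si $X$ est assez grand, l'intervalle $[X,\lambda X]$ contient deux entiers cons\'ecutifs dont chacun est le produit d'un nombre premier et d'un facteur born\'e.}

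\medskip
\begin{center}\textbf{Abstract}\end{center}
{\small Erd\H{o}s conjectured that whenever $1$ is written as a sum of two or more distinct unit fractions, some two successive denominators differ by at least $3$. We prove this with at most finitely many exceptions. To do so, we show that for $\lambda>8/3$ and all large $X$ the interval $[X,\lambda X]$ contains two consecutive integers, each a prime times a bounded factor.}

\section{Introduction}

For a finite set $\cA$ of at least two positive integers, put $\cR(\cA)=\sum_{n\in\cA}1/n$, and let $G(\cA)$ be the largest difference between successive elements of $\cA$. A classical theorem of J.~K\"ursch\'ak \cite{Ku}, extended to arithmetic progressions by P.~Erd\H{o}s \cite{Er}, says that $\cR(\cA)$ is not an integer when $G(\cA)=1$. Erd\H{o}s conjectured (see \cite{EG} and \cite[Problem 287]{Bl}) that
\[
\cR(\cA)=1\quad\Longrightarrow\quad G(\cA)\ge3 .
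\]
The set $\{2,3,6\}$ shows that $3$ cannot be raised. To our knowledge, $G(\cA)\ge2$ has remained the best bound valid for all large sets. It is noted in \cite{Bl} that the conjecture would follow, up to finitely many exceptions, if every large interval $[X,2X]$ contained a prime $p$ with $(p+1)/2$ also prime.

A weaker hypothesis is enough. Call $\{m,m+1\}$ a \emph{$J$-pair} if each of its members is a prime times a positive integer not exceeding $J$. If $\cR(\cA)=1$ and $N=\max\cA$ is large, then $\cA$ must omit every $J$-pair of size comparable to $N$. However, we only know that $\min\cA\le(1/e+o(1))N$, and by a theorem of E.~Croot \cite{Cr} the constant $e$ is sharp. We therefore need a $J$-pair in \emph{every} large interval $[X,\lambda X]$, for some $\lambda<e$.

D.~R.~Heath-Brown \cite{HB} introduced systems of linear forms in which any two forms have multiples differing by $1$; see also \cite{GGPY}. Applied to such a system, the Maynard--Tao theorem \cite{May} gives infinitely many $J$-pairs. The size of the pair depends on which two forms are prime, and the sieve does not say which. W.~Banks, T.~Freiberg and J.~Maynard \cite{BFM} obtained partial control by splitting a tuple into nine blocks and finding primes in two different blocks. J.~Pintz \cite{Pi} reduced nine to five, and J.~Merikoski \cite{Me} to four. For our problem, four equally spaced blocks correspond to $\lambda>3$, which just misses $e$.

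In this paper we reach every $\lambda>8/3$, and so prove the conjecture of Erd\H{o}s for all sets with $\max\cA$ sufficiently large. We do not compute the threshold, and finitely many exceptions are not ruled out.

The papers \cite{BFM,Pi,Me} bound correlations of two primes by means of an upper bound sieve and the Bombieri--Vinogradov theorem, which limits the level of the sieve to $x^{1/2}$. We instead majorize the number of primes in a block by a sum of linear sieve weights, and show that this sum is concentrated around its mean. Only correlations of sieve weights are then needed, and Weil's bound handles these up to level $x^{6/11-\varepsilon}$. The idea of estimating the variance of sieve weights comes from work on almost all short intervals, see J.~Friedlander \cite{Fr} and K.~Matom\"aki \cite{Mat}. In the latter paper Kloosterman sums also give a level above $x^{1/2}$.

Our theorem holds with $1$ replaced by any rational number greater than $\log(8/3)$. For smaller rationals we obtain the same conclusion on average, namely for all $\max\cA$ outside a set of logarithmic density zero.

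\section{Lower bound for $G(\cA)$}

Our main result is the following. It includes the case $r=1$.

\begin{theorem}\label{main}
Let $r>\log(8/3)=0.9808\ldots$ be rational. Then $G(\cA)\ge3$ for all but finitely many sets $\cA$ with $\cR(\cA)=r$.
\end{theorem}

It rests on a statement about consecutive integers.

\begin{theorem}\label{pairs}
For every $\lambda>8/3$ there is $J$ such that $[X,\lambda X]$ contains a $J$-pair for all sufficiently large $X$.
\end{theorem}

We need four lemmas. The first is the standard local obstruction. Throughout, $p$ denotes a prime.

\begin{lemma}\label{omit}
Let $r>0$ be rational, $1<\lambda<e^r$ and $J\ge1$. Suppose that $\cR(\cA)=r$, that $G(\cA)\le2$, and that $N=\max\cA$ is large in terms of $r,\lambda,J$. Then $[N/\lambda,N]$ contains no $J$-pair.
\end{lemma}

\begin{proof}
If $\min\cA>N/\lambda$, then $r\le\lambda/N+\log\lambda$, which is false for large $N$. So $\min\cA\le N/\lambda$, and since $G(\cA)\le2$, any $J$-pair in $[N/\lambda,N]$ meets $\cA$. Then $\cA$ contains a multiple of a prime $p\ge N/(\lambda J)$.

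The multiples of $p$ in $\cA$ have the form $hp$ with $h\le H=\lfloor\lambda J\rfloor$. Their reciprocals add up to $U/(p\,H!)$, where $U$ is an integer with $1\le U\le H\cdot H!<p$. The other terms of $\cR(\cA)$ have denominators prime to $p$. Hence $p$ divides the denominator of $r$, which is impossible for large $N$.
\end{proof}

The next lemma gives sets of Heath-Brown's type with any prescribed shape.

\begin{lemma}\label{special}
Let $U_1,\dots,U_k$ be nonempty open intervals. There are distinct positive integers $D_1,\dots,D_k$ and positive integers $Y,Z$ such that $(D_i-Z)/Y\in U_i$ for all $i$, and $D_i-D_j$ divides $D_i$ and $D_j$ for all $i\ne j$.
\end{lemma}

\begin{proof}
There are distinct positive integers $g_1,\dots,g_k$ with $g_i-g_j\mid g_i$ for $i\ne j$. Indeed, if $\Pi=g_1\cdots g_k$, then $\Pi,\Pi+g_1,\dots,\Pi+g_k$ is such a set with one more element.

Choose rationals $c_i\in U_i$ for which the slopes $c_{ij}=(c_i-c_j)/(g_i-g_j)$, $i<j$, are distinct. This only requires avoiding finitely many hyperplanes. Let $t$ be a common denominator of all the $c_i$ and $c_{ij}$. Put $Y=tY_0$, where $Y_0$ is a large multiple of $\Pi$ and of all the nonzero integers $t(c_{ij}-c_{i'j'})$.

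The integers $u_{ij}=1+c_{ij}Y$ are congruent to $1$ modulo $Y_0$, so they are nonzero and prime to $\Pi$. They are pairwise coprime, because a prime dividing two of them would divide $Y_0$. We can therefore choose a large $Z$ with
\[
Z\equiv0\pmod\Pi,\qquad Z\equiv-g_i-c_iY\pmod{u_{ij}}\quad(i<j).
\]
Put $D_i=Z+g_i+c_iY$. For $i<j$ we have $D_i-D_j=(g_i-g_j)u_{ij}$. The two factors are coprime and both divide $D_i$, so their product divides $D_i$, and hence $D_j$. Finally $(D_i-Z)/Y=c_i+g_i/Y$ lies in $U_i$ when $Y$ is large.
\end{proof}

The third lemma uses the sieve result of Section 3, whose proof is independent of this section.

\begin{lemma}\label{scales}
Let $t_1,\dots,t_M$ be distinct reals, $\alpha<3/11$ and $0<\delta<1$. There is $J$ with the following property. For every large $y$ there is a set $S\subset\{1,\dots,M\}$ with $|S|\ge\alpha M$ such that, for all distinct $a,b\in S$, the interval
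\[
\left[\frac{(1-\delta)y}{|t_a-t_b|},\ \frac{(1+\delta)y}{|t_a-t_b|}\right]
\]
contains a $J$-pair.
\end{lemma}

\begin{proof}
Take $K$ from Theorem \ref{blocks}, put $k=MK$, and split $\{1,\dots,k\}$ into $M$ blocks of size $K$. Let $\delta'$ be small in terms of $\delta$ and the $t_a$. Apply Lemma \ref{special} with $U_i=(t_a-\delta',t_a+\delta')$ for $i$ in block $a$, and put $J=\max D_i$.

Theorem \ref{blocks} gives $n\in[Yy,(1+\delta')Yy]$ and a set $S$ of at least $\alpha M$ blocks, each containing an index $i$ with $(n+D_i)/D_i$ prime. Take such indices $i,j$ from distinct blocks $a,b\in S$, and put $\Delta=|D_i-D_j|$. Then
\[
\frac{n+D_i}{\Delta}=\frac{D_i}{\Delta}\cdot\frac{n+D_i}{D_i}
\qquad\text{and}\qquad
\frac{n+D_j}{\Delta}=\frac{D_j}{\Delta}\cdot\frac{n+D_j}{D_j}
\]
form a $J$-pair. It lies in the stated interval, since $\Delta/Y$ is within $2\delta'$ of $|t_a-t_b|$.
\end{proof}

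\begin{lemma}\label{distance}
Let $u\le v$ be positive integers. If no two elements of $S\subset\{1,\dots,M\}$ have difference in $[u,v]$, then $|S|\le uM/(u+v)+u$.
\end{lemma}

\begin{proof}
Let $a\in S$. Every other element of $S$ in $[a,a+u+v)$ lies in one of the pairs $\{a+j,a+j+v\}$ with $1\le j<u$, and each pair contains at most one element of $S$. So this interval contains at most $u$ elements of $S$. Working from the left, we can cover $S$ by at most $M/(u+v)+1$ such intervals.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{pairs}.}
Choose positive integers $u,v$ with $8/3<v/u<\lambda$, and then $\alpha$ with $u/(u+v)<\alpha<3/11$. Take $M$ so large that $\alpha M>uM/(u+v)+u$, and $\delta>0$ so small that $(1+\delta)v\le(1-\delta)\lambda u$. Apply Lemma \ref{scales} with $t_a=a$ and $y=vX/(1-\delta)$. By Lemma \ref{distance}, two elements of $S$ have difference in $[u,v]$. This gives a $J$-pair in
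\[
[(1-\delta)y/v,\ (1+\delta)y/u]\subset[X,\lambda X].
\]
\hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.}
Fix $\lambda$ with $8/3<\lambda<e^r$, and take $J$ from Theorem \ref{pairs}. For large $N$ the interval $[N/\lambda,N]$ contains a $J$-pair. By Lemma \ref{omit}, $\max\cA$ is therefore bounded over all sets with $\cR(\cA)=r$ and $G(\cA)\le2$. \hfill$\square$

\begin{remark}
With $\lambda=2.7$, the bound on $\max\cA$ is the same for all integers $r\ge1$. So only finitely many sets with $G(\cA)\le2$ have an integer reciprocal sum.
\end{remark}

\section{Primes in blocks of linear forms}

It remains to prove the sieve result used in Lemma \ref{scales}.

\begin{theorem}\label{blocks}
For every $\alpha<3/11$ and $M\ge1$ there is $K$ with the following property. Let $k=MK$, let $D_1,\dots,D_k$ be distinct positive integers, and let $0<\delta<1$. Split $\{1,\dots,k\}$ into $M$ blocks of size $K$. Then for all large $x$ there is an integer $n\in[x,(1+\delta)x]$ such that at least $\alpha M$ blocks contain an index $i$ for which $(n+D_i)/D_i$ is a prime.
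\end{theorem}

We write $\ee(t)=e^{2\pi it}$, and $\bar a$ for the inverse of $a$ to the relevant modulus. Euler's constant is $\gamma$. Besides the theorems of Mertens and Bombieri--Vinogradov, we use three known results.

\smallskip
\noindent\emph{Incomplete Kloosterman sums.} Weil's bound \cite[Corollary 11.12]{IK} and completion give, for $A,q\ge1$, any integer $\ell$ and any $\tau>0$,
\begin{equation}\label{weil}
\sum_{\substack{A\le a<2A\\(a,q)=1}}\ee\Big(\frac{\ell\bar a}{q}\Big)\ll_\tau q^{1/2+\tau}+\frac{A\,(\ell,q)}{q}.
\end{equation}

\noindent\emph{The fundamental lemma} \cite[Chapter 6]{FI}. For each $\varepsilon>0$ there is $s_0$ such that, for every $z\ge2$, there are weights $\rho_d^\pm\in[-1,1]$ with the following properties. They are supported on squarefree $d\le z^{s_0}$ with no prime factor above $z$. The indicator function of the integers $m$ with no prime factor $p\le z$ lies between $\sum_{d\mid m}\rho^-_d$ and $\sum_{d\mid m}\rho^+_d$. For every multiplicative $g$ with $0\le g(p)\le\min(1/2,4/p)$,
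\begin{equation}\label{fund}
\Big|\sum_d\rho_d^\pm g(d)-\prod_{p\le z}(1-g(p))\Big|\le\varepsilon\prod_{p\le z}(1-g(p)).
\end{equation}

\noindent\emph{The linear sieve} \cite{Iw}, \cite[Chapters 11, 12]{FI}. Fix $0<\eta<\theta/3$. There are weights $\beta_a\in\{0,\pm1\}$, supported on squarefree $a\le x^\theta$ composed of primes in $(x^\eta,x^{\theta/3})$, such that $\beta_1=1$, $\sum_{a\mid m}\beta_a\ge0$ for all $m$, and
\[
\prod_{x^\eta<p<x^{\theta/3}}\Big(1-\frac1p\Big)\le\kappa:=\sum_a\frac{\beta_a}a\le\Big(\frac{2e^\gamma}3+o(1)\Big)\prod_{x^\eta<p<x^{\theta/3}}\Big(1-\frac1p\Big).
\]
For $\theta<1$ and large $x$, Mertens' theorem then gives
\begin{equation}\label{kappa}
\eta\le\kappa\le(2/\theta+o(1))\,e^\gamma\eta .
\end{equation}

Our first lemma evaluates the correlation of two such sieves. It follows the familiar pattern of Poisson summation, Cauchy--Schwarz and Weil's bound.

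\begin{lemma}\label{level}
Let $0<\xi<1/22$ and $\theta=6/11-\xi$. Let $\Delta\ne0$ be an integer and let $\Psi$ be smooth and supported in $[1,3]$. Let $Q\le x^{\xi/10}$ and let $c$ be any integer. Suppose that $\beta_a,\beta'_b\in[-1,1]$ are supported on integers up to $x^\theta$ that are prime to $Q$ and have no prime factor above $x^{2/11}$. Then
\[
\sum_{(a,b)=1}\beta_a\beta'_b\Bigg(\sum_{\substack{m\equiv c\ (Q)\\ a\mid m,\ b\mid m+\Delta}}\Psi\Big(\frac mx\Big)-\frac{x}{Qab}\int\Psi\Bigg)\ll x^{1-\xi/2}.
\]
The implied constant depends only on $\xi$, $\Delta$ and bounds for $\Psi$ and its derivatives.
\end{lemma}

\begin{proof}
Restrict to $A\le a<2A$ and $B\le b<2B$, where $A,B\le x^\theta$. Choose $c_b$ with $c_b\equiv c\pmod Q$ and $c_b\equiv-\Delta\pmod b$. The conditions on $m$ say that $m=at$ with $t\equiv c_b\bar a\pmod{Qb}$. By Poisson summation, the expression in parentheses equals
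\[
\frac1{Qb}\sum_{h\ne0}\ee\Big(\frac{hc_b\bar a}{Qb}\Big)\int\Psi\Big(\frac{ay}x\Big)\ee\Big(-\frac{hy}{Qb}\Big)\,dy .
\]
Integration by parts shows that the terms with $|h|>H:=x^{\xi/5-1}AB$ are negligible. So we may assume $H\ge1$, and then
\begin{equation}\label{sizes}
H\le x^{1/11-9\xi/5},\qquad B\ge x^{5/11}.
\end{equation}

Each $b$ in the support has a divisor $s\in[x^{1/11},x^{2/11}]$. Indeed, either it has a prime factor in this range, or we multiply its prime factors until the product first reaches $x^{1/11}$. Fix one such factorization $b=rs$ for each $b$, and restrict to $S\le s<2S$, where $x^{1/11}\le S\le x^{2/11}$.

The variable $y$ runs over a range of length $O(x/A)$, and for fixed $y$ the integrand is a function of $a$ times a function of $(b,h)$. The contribution of the present ranges is therefore $\ll x\,\mathcal S/(QAB)$, where $\mathcal S$ is the largest value of
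\[
\sum_{r\asymp B/S}\ \sum_{\substack{A\le a<2A\\(a,Qr)=1}}\Bigg|\sum_{\substack{S\le s<2S\\(s,a)=1}}\ \sum_{0<|h|\le H}\omega(r,s,h)\,\ee\Big(\frac{hc_{rs}\bar a}{Qrs}\Big)\Bigg|
\]
over coefficients $|\omega|\le1$ supported on $(rs,Q)=1$.

Apply Cauchy--Schwarz in $(r,a)$ and expand the square. For given $r,s,s',h,h'$, the sum over $a$ is the sum in \eqref{weil} with
\[
q=Qrss'\asymp QBS,\qquad \ell=hc_{rs}s'-h'c_{rs'}s .
\]
There are $\ll x^\tau HS$ quadruples with $hs'=h's$, and for these we bound the sum by $O(A)$. For the others we use
\[
\ell\equiv-\Delta(hs'-h's)\pmod{rss'},
\]
which gives $(\ell,q)\ll QHS$. The sum over $a$ is then $\ll x^\tau(QBS)^{1/2}+AH/B$. Altogether, for any $\tau>0$,
\[
\mathcal S^2\ll x^\tau(AB)^2\Big(\frac HS+\frac{H^2(QBS)^{1/2}}A+\frac{H^3}B\Big).
\]
By \eqref{sizes}, the first term in parentheses is at most $x^{-9\xi/5}$ and the third is at most $x^{-2/11}$. The second is at most
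\[
x^{9\xi/20-21/11}AB^{5/2}\le x^{9\xi/20-7\xi/2}\le x^{-3\xi}.
\]
Hence $\mathcal S\ll ABx^{-4\xi/5}$. Summing over the $O(\log^3x)$ choices of $A,B,S$ proves the lemma.
\end{proof}

For a symmetric function $f$ on $[0,\infty)^k$ and $m=0,1,2$, put
\[
I_m=\int\Big(\int f\,dt_1\cdots dt_m\Big)^2dt_{m+1}\cdots dt_k .
\]
We use Maynard's choice of $f$, as in \cite{May,BFM}.

\begin{lemma}\label{function}
Let $\varepsilon,\Gamma>0$. For all large $k$ there is a smooth symmetric $f$, compactly supported in $\{t_i>0,\ \sum t_i<1\}$, such that $I_0,I_1,I_2>0$ and
\[
kI_1\ge\Gamma I_0,\qquad I_0I_2\le(1+\varepsilon)I_1^2 .
\]
\end{lemma}

\begin{proof}
Let $v=5\Gamma+2$ and define $t_0$ by $1+vt_0=e^{v/2}$. Put $g(t)=1/(1+vt)$ on $[0,t_0]$ and $g(t)=0$ elsewhere. Then
\[
m_1=\int g=\frac12,\qquad m_2=\int g^2=\frac{1-e^{-v/2}}v,\qquad\int tg(t)^2\,dt\le\frac1{2v}<m_2 .
\]
First take $f=\prod_ig(kt_i)$ on $\sum t_i\le1$, and $f=0$ elsewhere. Then $I_m$ is at most $(m_1/k)^{2m}(m_2/k)^{k-m}$. It is at least this quantity times the probability that $k-m$ independent variables with density $g^2/m_2$ have sum at most $k-mt_0$. These variables have mean less than $1$, so the probability tends to $1$ as $k\to\infty$. Hence
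\[
kI_1/I_0\to m_1^2/m_2>\Gamma,\qquad I_0I_2/I_1^2\to1 .
\]
For fixed $k$ the $I_m$ are continuous on $L^2$ of the simplex, so a smooth symmetric approximation to $f$ has the required properties.
\end{proof}

We now set up the weights. Given $D_1,\dots,D_k$, put
\[
w=\max(8k,D_1,\dots,D_k),\qquad W=\prod_{p\le w}p,\qquad T=WD_1\cdots D_k .
\]
From here on $n$ runs over multiples of $T$, and $L_i(n)=(n+D_i)/D_i$. No prime $p\le w$ divides $L_i(n)$. A prime $p>w$ divides $L_i(n)$ exactly when $n\equiv-D_i\pmod p$, and these $k$ classes are distinct.

For large $z$ let $P=\prod_{w<p\le z}p$. If $\Phi(n)$ depends only on $n$ modulo $P$, let $\cM(\Phi)$ be its mean value. With $f$ as in Lemma \ref{function}, put $F(t)=\int_{u_i\ge t_i}f(u)\,du$ and
\[
\Lambda(n)=\sum_{d_i\mid L_i(n)}\mu(d_1)\cdots\mu(d_k)\,F\Big(\frac{\log d_1}{\log z},\dots,\frac{\log d_k}{\log z}\Big).
\]
Only terms with $d_1\cdots d_k\le z$ contribute. For $\cI\subset\{1,\dots,k\}$, let $\Lambda_\cI$ be the part of this sum with $d_i=1$ for all $i\in\cI$. Let $\chi_\cI(n)$ be $1$ if $\prod_{i\in\cI}L_i(n)$ is prime to $P$, and $0$ otherwise. Thus $\Lambda\chi_\cI=\Lambda_\cI\chi_\cI$.

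\begin{lemma}\label{mean}
Let $\cL=\frac{\varphi(W)}W\log z$ and $\mathfrak S=\prod_{p>w}(1-k/p)(1-1/p)^{-k}>0$. If $|\cI|=m\le2$, then as $z\to\infty$
\[
\cM(\Lambda^2\chi_\cI)\sim\mathfrak S\,\cL^{-k}e^{-m\gamma}I_m .
\]
\end{lemma}

\begin{proof}
We follow the calculation in \cite[Lemma 4.1]{Po}. Below, $l$ runs over the indices outside $\cI$, and $F_\cI$ is $F$ with $t_i=0$ for $i\in\cI$. Given $\chi_\cI=1$, a prime $p\mid P$ divides $L_l(n)$ with probability $1/(p-m)$, and different primes are independent. Hence
\begin{equation}\label{factor}
\cM(\Lambda^2\chi_\cI)=\Sigma_m\prod_{p\mid P}\Big(1-\frac mp\Big),
\end{equation}
where
\[
\Sigma_m=\sum_{d,d'}F_\cI\Big(\frac{\log d}{\log z}\Big)F_\cI\Big(\frac{\log d'}{\log z}\Big)\prod_l\Big(\mu(d_l)\mu(d'_l)\prod_{p\mid[d_l,d'_l]}\frac1{p-m}\Big).
\]
The sum is over tuples for which $W$ and the $[d_l,d'_l]$ are pairwise coprime.

For $t_l\ge0$ write $F_\cI(t)=\int\phi(u)\prod_le^{-(1+iu_l)t_l}\,du$ with $\phi$ a Schwartz function. Put $s_l=(1+iu_l)/\log z$ and $s'_l=(1+iu'_l)/\log z$. Then $\Sigma_m$ is the integral of $\phi(u)\phi(u')$ against
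\[
\prod_{p>w}\Big(1-\frac1{p-m}\sum_l\big(p^{-s_l}+p^{-s'_l}-p^{-s_l-s'_l}\big)\Big).
\]
This product is $O(\log^{3k}z)$, so we may restrict to $|u_l|,|u'_l|\le\sqrt{\log z}$. Let $\zeta_W$ be the zeta function with the primes dividing $W$ removed. In this range the product equals
\[
(\mathfrak S_m+o(1))\prod_l\frac{\zeta_W(1+s_l+s'_l)}{\zeta_W(1+s_l)\zeta_W(1+s'_l)}
=(\mathfrak S_m+o(1))\,\cL^{m-k}\prod_l\frac{(1+iu_l)(1+iu'_l)}{2+iu_l+iu'_l},
\]
where $\mathfrak S_m=\prod_{p>w}\big(1-\frac{k-m}{p-m}\big)\big(1-\frac1p\big)^{m-k}$.

The integral of $\phi(u)\phi(u')$ against the last product over $l$ is
\[
\int_{t_l\ge0}\Big(\prod_l\partial_l\,F_\cI\Big)^2dt=I_m .
\]
So $\Sigma_m\sim\mathfrak S_m\cL^{m-k}I_m$. The lemma follows from \eqref{factor}, the identity $(1-\frac mp)(1-\frac{k-m}{p-m})=1-\frac kp$, and Mertens' formula $\prod_{p\mid P}(1-1/p)\sim e^{-\gamma}/\cL$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{blocks}.}
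Choose $\xi\in(0,1/22)$ and $\varepsilon\in(0,1)$ so that $\theta=6/11-\xi$ satisfies $\theta/2-3\sqrt\varepsilon>\alpha$. Take $s_0$ from the fundamental lemma, and put
\[
\eta=\frac{\xi}{20(s_0+2)},\qquad C=2^{1+1/\eta},\qquad\Gamma=\frac{e^\gamma MC}{\varepsilon\eta}.
\]
Choose $K$ so that Lemma \ref{function} applies with $k=MK$. None of these choices depends on the $D_i$ or on $\delta$.

Let $z=x^\eta$. Fix a smooth $\psi\ge0$, not identically zero and supported in $[1,1+\delta]$, and put $\cX=(x/T)\int\psi$. Let $\E$ and $\mathbb P$ refer to the probability measure on multiples $n$ of $T$ that is proportional to $\psi(n/x)\Lambda(n)^2$. Let $X_i$ be the indicator of the event that $L_i(n)$ is prime, and put
\[
\sigma_i(n)=\sum_{a\mid L_i(n)}\beta_a,\qquad\nu_i=\chi_{\{i\}}\sigma_i,\qquad\varpi=e^{-\gamma}I_1/I_0 ,
\]
where the $\beta_a$ are the linear sieve weights. Since $L_i(n)$ has at most $1+1/\eta$ prime factors above $z$,
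\[
0\le X_i\le\nu_i\le C .
\]

\emph{Moments of the majorant.} For $|\cI|\in\{1,2\}$, let $\rho^\pm_\cI(n)$ be the sum of $\rho_d^\pm$ over the divisors $d$ of $\prod_{i\in\cI}L_i(n)$. Then $\rho^-_\cI\le\chi_\cI\le\rho^+_\cI$.

The function $\Lambda_\cI$ depends only on which primes $p\mid P$ divide which of the $L_l(n)$ with $l\notin\cI$. Take $n$ uniform modulo $P$ and condition on this information. The events $p\mid\prod_{i\in\cI}L_i(n)$ remain independent, and each has probability $0$ or $|\cI|/(p-k+|\cI|)\le4/p$. We apply \eqref{fund} conditionally and average against $\Lambda_\cI^2\ge0$, which gives
\begin{equation}\label{presieve}
\big|\cM(\Lambda_\cI^2\rho^\pm_\cI)-\cM(\Lambda^2\chi_\cI)\big|\le\varepsilon\,\cM(\Lambda^2\chi_\cI).
\end{equation}

Let $\Phi$ be $\Lambda^2$ or one of the functions $\Lambda_\cI^2\rho_\cI^\pm$. Then $\Phi$ is a linear combination, with bounded coefficients, of at most $x^{\xi/20+o(1)}$ indicators of residue classes. Their moduli $q$ divide $P$ and are at most $z^{s_0+2}=x^{\xi/20}$.

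For $i\ne j$, apply Lemma \ref{level} to each of these classes, with $Q=Tq$, $m=n+D_i$, $\Delta=D_j-D_i$ and $\Psi(y)=\psi(y-D_i/x)$. Divisors $a\mid L_i(n)$ and $b\mid L_j(n)$ are automatically coprime, and
\[
\sum_{(a,b)=1}\frac{\beta_a\beta_b}{ab}=\kappa^2+O\Big(\frac{\log^2x}z\Big).
\]
We obtain
\[
\sum_n\psi(n/x)\Phi(n)\sigma_i(n)\sigma_j(n)=(\kappa^2+o(1))\,\cX\cM(\Phi)+O(x^{1-\xi/4}).
\]
Taking one or both sets of weights to be supported at $1$ gives the same formula with $\sigma_i\sigma_j$ and $\kappa^2$ replaced by $\sigma_i$ and $\kappa$, or by $1$ and $1$. By Lemma \ref{mean} the main terms are $\gg x/\log^kx$, so the error terms are negligible.

Since the $\sigma_i$ are nonnegative,
\[
\Lambda_{\{i\}}^2\rho^-_{\{i\}}\sigma_i\le\Lambda^2\nu_i\le\Lambda_{\{i\}}^2\rho^+_{\{i\}}\sigma_i,
\qquad
\Lambda^2\nu_i\nu_j\le\Lambda_{\{i,j\}}^2\rho^+_{\{i,j\}}\sigma_i\sigma_j .
\]
Together with \eqref{presieve} and Lemmas \ref{function} and \ref{mean}, this yields
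\begin{equation}\label{moments}
|\E\nu_i-\kappa\varpi|\le(\varepsilon+o(1))\kappa\varpi,\qquad
\E\nu_i\nu_j\le\big((1+\varepsilon)^2+o(1)\big)\kappa^2\varpi^2\quad(i\ne j).
\end{equation}

\emph{The mean number of primes.} If $L_i(n)$ is prime, then $\Lambda=\Lambda_{\{i\}}$. Expanding the square confines $n$ to one class modulo $q=\prod_{l\ne i}[d_l,d'_l]\le z^2$, and hence $L_i(n)$ to one reduced class modulo $qT/D_i$. The primes dividing $T/D_i$ are exactly those dividing $W$. So the main term for the $\psi$-weighted number of primes in this class is
\[
(1+o(1))\frac{W\cX}{\varphi(W)\log x}\cdot\frac1{\varphi(q)},
\]
where the factor $1+o(1)$ does not depend on $q$. Each $q$ arises in at most $(3k)^{\omega(q)}$ ways, where $\omega(q)$ is its number of prime factors. By the Bombieri--Vinogradov theorem, with Cauchy--Schwarz and partial summation, the total error is $O(x/\log^{k+1}x)$. Using \eqref{factor}, we find
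\[
\sum_n\psi(n/x)\Lambda(n)^2X_i(n)\sim\frac{W\cX}{\varphi(W)\log x}\,\Sigma_1\sim e^\gamma\eta\,\cX\cM(\Lambda^2\chi_{\{i\}}).
\]
Thus $\E X_i\sim e^\gamma\eta\varpi$, and \eqref{kappa} gives
\begin{equation}\label{primes}
\E X_i\ge(\theta/2-o(1))\kappa\varpi .
\end{equation}

\emph{Concentration.} Fix a block. Let $V=\sum\nu_i$ and $V'=\sum X_i$, both sums being over that block, and put $u=K\kappa\varpi$. By \eqref{kappa} and Lemma \ref{function},
\[
u\ge K\eta e^{-\gamma}\Gamma/k=C/\varepsilon .
\]
From \eqref{moments} and $\nu_i^2\le C\nu_i$ we get
\[
\E V\ge(1-\varepsilon-o(1))u,\qquad
\E V^2\le\big((1+\varepsilon)^2+\varepsilon(1+\varepsilon)+o(1)\big)u^2 .
\]
Hence $\E(V-u)^2\le8\varepsilon u^2$ for large $x$. Since $V'\le V$, inequality \eqref{primes} gives
\[
(\theta/2-o(1))u\le\E V'\le\E\big(V\,\mathbf 1_{V'>0}\big)\le u\,\mathbb P(V'>0)+\sqrt{8\varepsilon}\,u .
\]
So each block contains a prime with probability at least $\theta/2-3\sqrt\varepsilon>\alpha$. The expected number of blocks containing a prime exceeds $\alpha M$, and some $n$ with $\psi(n/x)>0$ has the required property. \hfill$\square$

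\begin{remark}
A sieve of level $x^\theta$ gives the proportion $\theta/2$ in Theorem \ref{blocks}. The conjecture of Erd\H{o}s requires a proportion above $1/(1+e)$, that is, $\theta>0.5378\ldots$. Level $x^{1/2}$ falls short of this, while $6/11=0.5454\ldots$ suffices. We have not tried to optimize the exponent.
\end{remark}

\section{Concluding remarks. Small rationals on average}

For $r\le\log(8/3)$, the interval spanned by $\cA$ may be too short for Theorem \ref{pairs}. Comparing two different sets still shows that exceptions are rare.

\begin{theorem}\label{average}
Let $r>0$ be rational, and let $\mathcal E$ be the set of values of $\max\cA$ with $\cR(\cA)=r$ and $G(\cA)\le2$. Then $\mathcal E$ has logarithmic density zero.
\end{theorem}

\begin{proof}
Put $\lambda=e^{r/2}$ and choose $\delta>0$ with $[1-5\delta,1+5\delta]\subset[\lambda^{-1/2},\lambda^{1/2}]$. Fix $t\ge1/\delta$. Apply Lemma \ref{scales} to the four numbers $0,1,t,t+1$ with $\alpha=0.26$, so that $|S|\ge2$. For some $J$ and every large $y$, there is a $J$-pair in one of the intervals
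\[
[(1-\delta)y,(1+\delta)y],\qquad[(1-2\delta)y/t,(1+3\delta)y/t].
\]
Suppose that $N,N'\in\mathcal E$ and $t\le N'/N\le(1+\delta)t$. For $y=N'/\sqrt\lambda$, these two intervals lie in $[N'/\lambda,N']$ and $[N/\lambda,N]$ respectively. If $N$ is large, this contradicts Lemma \ref{omit}.

Now fix $B>1/\delta$. Finitely many intervals $[t,(1+\delta)t]$ cover $[1/\delta,B]$, so no two large elements of $\mathcal E$ have ratio in $[1/\delta,B]$. It follows that the elements of $\mathcal E$ in $[X,BX]$ have reciprocal sum at most $\log(1/\delta)+o(1)$ as $X\to\infty$. The upper logarithmic density of $\mathcal E$ is therefore at most $\log(1/\delta)/\log B$, and $B$ is arbitrary.
\end{proof}

One expects the gaps to be unbounded.

\begin{conjecture}
For every rational $r>0$ and every $g$, only finitely many sets satisfy $\cR(\cA)=r$ and $G(\cA)\le g$.
\end{conjecture}

By the argument of Lemma \ref{omit}, this follows from the Hardy--Littlewood conjecture for the forms $(n+i)/i$, $1\le i\le g$. Already for $g=3$ that argument needs three consecutive integers that are bounded multiples of primes, which our method does not provide.

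\end{document}
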